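# Offline Point Location and 3D Convex Hulls in $O(n(\log\log n)^2)$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chan and Pătraşcu showed that on the word RAM, $n$ points can be located in a planar subdivision with $m$ edges in time $n\cdot 2^{O(\sqrt{\log\log m})}+O(m)$. We give a deterministic algorithm with running time $O(n(\log\log m)^2+m)$ for every word size. Three-dimensional convex hulls can therefore be computed in $O(n(\log\log n)^2)$ expected time. The result follows from a general theorem: a large batch of queries can be routed through a balanced linear decision tree of height $D$, in any fixed dimension, in $O(\log^2 D)$ time per query.

## 1. Introduction

We use the standard word RAM with $w$-bit words, where a word is long enough to address the memory used. Arithmetic, comparisons, shifts and bitwise operations on $O(w)$-bit integers take constant time. Division is not essential (see the end of Section 5). Coordinates are integers or rationals of $O(w)$ bits. Logarithms are binary, and $\log\log$ is understood to be at least 1.

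In *offline planar point location*, we are given a connected polygonal subdivision with $m$ edges and $n$ query points. We must find the face containing each point. In the *slab problem*, we locate the points among $m$ disjoint segments that cross a vertical slab and are given in sorted order. Its higher-dimensional version has sorted hyperplanes that do not meet inside a vertical prism.

### Previous results

Chan and Pătraşcu [1] gave an online structure with query time $O(\log m/\log\log m)$. They then obtained much better offline bounds [2], listed below. To my knowledge these have remained the best bounds valid for all word sizes.

Buchin and Mulzer [3] reduced planar Delaunay triangulations to sorting. As noted in [2], this does not cover point location or general 3D hulls. See [4] for recent work on which geometric problems benefit from presorting.

| Problem | Previous bound [2] | This paper |
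|---|---|---|
| Planar slab problem and offline point location | $n\,2^{O(\sqrt{\log\log m})}+O(m)$ | $O(n(\log\log m)^2+m)$ |
| Slab problem in fixed dimension $\ge3$ | $n\,2^{O(\sqrt{\log\log m})}\log^{1+o(1)}w+O(m)$ | $O(n(\log\log m)^2+m)$ |
| 3D hull with $H$ vertices (expected) | $n\,2^{O(\sqrt{\log\log H})}$ | $O(n(\log\log H)^2)$ |
| $n$ segments with $K$ intersections (expected) | $n\,2^{O(\sqrt{\log\log n})}+O(K)$ | $O(n(\log\log n)^2+K)$ |

### New results

**Theorem 1.** Offline planar point location, and the slab problem in any fixed dimension, can be solved deterministically in $O(n(\log\log m)^2+m)$ time.

A *linear decision tree* in dimension $d$ is a binary tree with a row vector $a_v\in\mathbb Z^d$ at each internal node $v$. A query $q\in\mathbb Z^d$ goes right at $v$ if $a_vq>0$, and left otherwise. Let $h(v)$ be the height of the subtree rooted at $v$.

**Theorem 2.** For each fixed $d$ there is a constant $\kappa$ such that the following holds for every fixed $\varepsilon>0$. Suppose we are given $n$ queries and a linear decision tree of height at most $D$, where $2\le D=O(w)$ and all entries have $O(w)$ bits. The leaves reached by the queries can be found deterministically in time
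$$O\Big(n\log^2D+D^{\kappa}\sum_v2^{\varepsilon h(v)}\Big).$$

Theorem 2 also covers polynomial tests of bounded degree: replace each query by its vector of monomials.

### Approach

A basic observation of [1, 2] is that a low-precision step either eliminates segments or shrinks the universe. The algorithm of [2] bootstraps this observation and loses a constant factor at each level. Those losses produce the factor $2^{O(\sqrt{\log\log m})}$.

We give each query a coordinate system built from tests on its own search path. In one *move*, the query either descends in the tree or replaces a coordinate by the current test. Every replacement increases a determinant, so there are few replacements.

Making $t$ moves requires a number of bits proportional to $t$. Thus $2t$ moves split into two subproblems, each with exactly half as many bits, and no constant factor accumulates. The recursion has the shape of the Knuth–Schönhage half-GCD algorithm [5].

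To regroup packed queries we use bucketing and transposition from integer sorting [6, 7, 8], and we reverse the regrouping as in [2]. We prove the versions we need.

## 2. Frames and moves

Sections 2–5 prove Theorem 2. We write $\|\cdot\|$ for the maximum norm of a column vector and for the maximum absolute row sum of a matrix. Floors are taken entrywise.

Append a coordinate 1 to every query, replace $a_v$ by $(2a_v,-1)$, and call the new dimension $d$. Search paths do not change. Every test value is now an odd integer, so
$$|a_vq|\ge1.\tag{1}$$

Round $D$ up to a power of two that is at least 4. Let $\lambda$ be the power of two with $\log D\le\lambda<2\log D$. Choose a positive integer $u$ such that $W=uD=O(w)$ and all input entries have absolute value at most $2^W$.

A **frame** at node $v$ is a $d\times d$ matrix $F$ satisfying two conditions:

- Each row is given in the form $2^{-e}a$. Here $e\ge0$ is a multiple of $u$, and $a$ is either a standard unit vector or the test vector of a node on the path from the root to $v$, inclusive.
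- $|\det F|\ge2^{-dW}$.

**Lemma 3.** Every frame satisfies $|\det F|\le d!\,2^{dW}$, and its exponents are $O(W)$. There are $O(D^{2d})$ frames at each node.

*Proof.* If the exponents are $e_1,\dots,e_d$, then
$$2^{-dW}\le|\det F|\le d!\,2^{dW-\sum e_i}.$$
Hence $\sum e_i\le2dW+\log d!$. Each row therefore has $O(D)$ possible exponents and $O(D)$ possible vectors. ∎

By Cramer's rule, frames and their inverses have $O(w)$-bit rational entries.

A **state** is a pair $s=(v,F)$, where $F$ is a frame at $v$. It is **valid** for $q$ if $v$ lies on the search path of $q$ and $\|Fq\|\le1$. The state $(\text{root},2^{-W}I)$ is valid for every query.

Moves depend on a parameter $\rho$, a positive multiple of $u$. Consider a state $(v,F)$ with $v$ internal. Put $c=a_vF^{-1}$, and let $i$ be the first index maximizing $|c_i|$. Let $e$ be the unique multiple of $u$, possibly negative, for which $\gamma=2^{-e}c$ satisfies
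$$2^\rho\le|\gamma_i|<2^{\rho+u}.\tag{2}$$
These quantities do not depend on the query. For a query $q$, put
$$y=\gamma Fq=2^{-e}a_vq.$$
There are three moves.

| Move | Effect | Legal for $q$ when |
|---|---|---|
| right | replace $v$ by its right child | $y>0$ |
| left | replace $v$ by its left child | $y<0$ |
| zoom | replace row $i$ of $F$ by $2^{-e}a_v$ | $\lvert y\rvert\le1$ |

More than one move may be legal. This overlap lets us choose a move from an approximation of $y$. At a leaf we set $\gamma=0$, and the only move is a zoom that does nothing.

Define
$$b=2\rho+\lceil\log d\rceil+3.$$
Since $u\le\rho$, inequality (2) gives
$$\sum_j|\gamma_j|\le d\,2^{2\rho}\le2^b/8.\tag{3}$$
Also $2^b\ge32d$.

**Lemma 4.** Start from a state $(v,F)$ valid for $q$.

(a) A legal move leads to a state valid for $q$.

(b) A legal zoom at an internal node multiplies $|\det F|$ by at least $2^\rho$.

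(c) If $t\ge1$ legal moves lead to the frame $F'$, then $\|F'F^{-1}\|\le2^{tb}/8$.

*Proof.* Legal left and right moves follow the search path and do not change $F$.

A zoom at an internal node replaces $F$ by $GF$, where $G$ is the identity matrix with row $i$ replaced by $\gamma$. Since $\det G=\gamma_i$, part (b) follows from (2).

Legality and (1) give $2^e\ge|a_vq|\ge1$, so $e\ge0$. Together with (b), this shows that $GF$ is a frame. The only coordinate of $Fq$ that changes becomes $y$, and $|y|\le1$. This proves (a).

By (3), each move multiplies the frame on the left by a matrix of norm at most $2^b/8$. This proves (c). ∎

We will always have $\rho\le W$, and hence $|e|=O(W)$. The effect of a move can therefore be computed exactly in $O(D)$ time by trying all candidates for $e$.

## 3. Few moves need few bits

A **$t$-sketch** of $q$ in the frame $F$ is an integer vector $X$ with
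$$\|X-2^{tb}Fq\|\le2.$$

**Lemma 5.** Let $(v,F)$ be valid for $q$, let $t\ge1$, and put $A=2^{tb}$.

(a) Suppose $t=1$ and $X$ is a 1-sketch in $F$. Compute $Y=\lfloor A\gamma\rfloor X$. Choose *right* if $Y\ge A^2/2$, *left* if $Y\le-A^2/2$, and *zoom* otherwise. The chosen move is legal.

(b) If $X$ is a $2t$-sketch in $F$, then $\lfloor X/A\rfloor$ is a $t$-sketch in $F$.

(c) Suppose $X$ is a $2t$-sketch in $F$, and $t$ legal moves lead to $F'$. Put $M=F'F^{-1}$. Then
$$X'=\big\lfloor\,\lfloor A^2M\rfloor X/A^3\,\big\rfloor$$
is a $t$-sketch in $F'$.

All products and partial sums have absolute value at most $A^3$ in (a) and at most $A^5$ in (c).

*Proof.* Write $z=Fq$, so $\|z\|\le1$. Recall that $A\ge32d$.

(a) We have $\|X\|\le2A$ and
$$Y-A^2y=(\lfloor A\gamma\rfloor-A\gamma)X+A\gamma(X-Az).$$
By (3),
$$|Y-A^2y|\le2dA+A^2/4\le\tfrac5{16}A^2.$$
So *right* is chosen only when $y>0$, *left* only when $y<0$, and *zoom* only when $|y|<13/16$.

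(b) The error is at most $2/A+1\le2$.

(c) We have $\|X\|\le2A^2$, and Lemma 4 gives $\|M\|\le A/8$. Moreover,
$$\lfloor A^2M\rfloor X-A^4F'q=(\lfloor A^2M\rfloor-A^2M)X+A^2M(X-A^2z).$$
The right side has norm at most $2dA^2+A^3/4\le\frac5{16}A^3$. Dividing by $A^3$ and rounding gives $\|X'-AF'q\|\le5/16+1\le2$.

The intermediate values are bounded by $(A^2/8+d)\,2A\le A^3$ in (a), and by $(A^3/8+d)\,2A^2\le A^5$ in (c). ∎

## 4. Making $L$ moves in $O(\log D)$ time per query

**Proposition 6.** Let $L\le D/\lambda$ be a power of two, and put $\rho=W/(\lambda L)$. Suppose one state $s$ is valid for each of $N$ queries. In time
$$O(N\lambda)+20^LD^{O(1)}$$
we can find, for each query, a sequence of $L$ legal moves from $s$ and the resulting state.

This $\rho$ is a positive multiple of $u$, because $D/(\lambda L)$ is a positive integer. Since $b=O(\rho)$, we also have
$$\lambda Lb=O(w).\tag{4}$$

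### 4.1 Packed representation

Let $t\le L$ be a power of two. A **$t$-block** holds the $t$-sketches of $L/t$ queries, all in the same frame. It consists of $d$ integers, one per coordinate. Each has the form $\sum_j x_j2^{jf}$, where $x_j$ belongs to the $j$-th query and the field width is $f=4tb$. A block thus has $4Lb$ bits per coordinate, *independently of $t$*.

The **answer word** of a $t$-block has $L/t$ fields of $2t$ bits. Each field encodes $t$ moves, at two bits per move. An answer word always has $2L$ bits.

We use the following operations. All required masks can be built in $D^{O(1)}$ time.

**Arithmetic.** A linear combination whose integer coefficients are common to all fields is computed by ordinary multiplications and additions.

Suppose all field values have absolute value less than $2^{f-1}$. Adding $2^{f-1}$ to every field turns them into nonnegative $f$-bit strings whose top bits indicate the signs. This gives parallel comparison with a common threshold. To compute all $\lfloor x_j/2^k\rfloor$ for $k<f$, add the same bias, shift right by $k$, clear the top $k$ bits of each field, and subtract $2^{f-1-k}$ from each field.

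In Lemma 5(a) the fields have $4b$ bits, and in parts (b) and (c) they have $8tb$ bits. The bounds in the lemma therefore exclude overflow. Once its coefficients are known, each part of Lemma 5 takes $O(1)$ time per block.

**Pairing.** Suppose the contents of two $2t$-blocks have been reduced to $t$-sketches in a common frame. If $P$ and $P'$ are their integers for one coordinate, then $P+2^{4tb}P'$ interleaves them. This produces one $t$-block in $O(1)$ time. A block without a partner is paired with a copy of itself.

To *unpair* the answer word of this $t$-block, separate its even and odd fields by masks and a shift. Each original block receives a word with fields of $4t$ bits, whose lower halves contain the $t$ moves.

**Transposition.** A *tile* consists of $g$ blocks with $g$ fields each, where $g\le L$ is a power of two. Each coordinate of a tile is a $g\times g$ matrix whose rows are the blocks. After adding the bias, its entries are bit strings.

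The matrix is transposed in $\log g$ stages. Stage $j$ exchanges entries $(i,k+2^j)$ and $(i+2^j,k)$ for all $i,k$ whose $j$-th bits are zero. This takes $O(1)$ masks and shifts per pair of rows.

By (4), corresponding rows of $\lambda$ tiles fit side by side in $O(1)$ words. Using repeated masks, we transpose these $\lambda$ tiles simultaneously. Including concatenation and separation, the cost is $O(g\lambda+g\log g)=O(g\lambda)$ for $g\lambda$ blocks.

Hence tiles containing $B$ blocks in total can be transposed in $O(B+g\lambda)$ time. The same holds for their answer words.

### 4.2 The recursion

The procedure $\mathrm{Advance}(s,t,\mathcal B)$ receives a list $\mathcal B$ of $t$-blocks in the frame of $s$. The state $s$ must be valid for every query represented. For each block, the procedure returns an answer word with $t$ legal moves for each of its queries.

**One move.** Apply Lemma 5(a) to every block. This leaves a two-bit code in each of its $L$ fields. Gather the codes into an answer word with $\log L$ mask-and-shift steps, each of which joins adjacent groups of codes.

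**$2t$ moves.** Each input block has $g=L/(2t)$ fields.

1. Apply Lemma 5(b) to copies of the blocks and pair them. Call $\mathrm{Advance}(s,t,\cdot)$ and unpair the answers. Each input block now has a $2L$-bit *pattern* listing the first $t$ moves of its queries.
2. Distribute the input blocks into $4^L$ buckets by pattern. Pad each nonempty bucket to a multiple of $g$ blocks by copying one of its blocks. Divide each bucket into tiles, and transpose all tiles.
3. The $j$-th block of a transposed tile contains the $j$-th queries of $g$ blocks with the same pattern. These queries all made the same sequence $\sigma$ of $t$ moves. Put this block in a list $\mathcal B_\sigma$, remembering its tile and position.
4. For each nonempty $\mathcal B_\sigma$, compute the state $s_\sigma$ reached from $s$ by $\sigma$. Apply Lemma 5(c) to its blocks and pair them. Call $\mathrm{Advance}(s_\sigma,t,\cdot)$ and unpair the answers.
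5. Transpose these answers back within their tiles and discard the padding. Shift each word left by $2t$ bits and combine it by bitwise OR with the pattern from step 1.

**Correctness.** Use induction on the number of moves. The base case is Lemma 5(a). Lemma 5(b) gives the precondition for the call in step 1, so the first $t$ moves are legal. Lemmas 4(a) and 5(c) then give the preconditions for the calls in step 4. Padding only duplicates queries, so it preserves the preconditions.

**Running time.** Let $T_t(B)$ be the maximum time for $t$ moves on $B$ blocks. Choose $\Gamma=4^LD^{O(1)}$ large enough to cover the work in one call that is not proportional to $B$. This includes masks, buckets, padding, and the states and matrices for at most $3^L$ sequences.

For a suitable constant $c_0$, the base case costs at most $c_0\lambda B+\Gamma$. Any other call costs at most $c_0B+\Gamma$, apart from its recursive calls.

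A call for $2t$ moves makes at most $1+3^t$ recursive calls. Enlarging $\Gamma$ if necessary, their total number of blocks is at most
$$\frac B2+\frac{B+g4^L}2+(1+3^t)\le B+\Gamma.\tag{5}$$
The essential point is that the coefficient of $B$ in (5) is exactly 1.

Put $\Gamma'=(2c_0\lambda+1)\Gamma$. We claim that
$$T_t(B)\le c_0(\lambda+\log t)B+5^t\Gamma'.$$
This holds for $t=1$. By induction, (5), and $\log t\le\lambda$,
$$\begin{aligned}
T_{2t}(B)&\le c_0B+\Gamma+c_0(\lambda+\log t)(B+\Gamma)+(1+3^t)5^t\Gamma'\\
&\le c_0(\lambda+\log(2t))B+(2+3^t)5^t\Gamma'.
\end{aligned}$$
Since $2+3^t\le5^t$, the claim follows.

*Proof of Proposition 6.* An $L$-block holds a single query. Compute its sketch $\lfloor2^{Lb}Fq\rfloor$ from the original query in $O(1)$ time. Then call $\mathrm{Advance}(s,L,\cdot)$, which takes $O(N\lambda)+20^LD^{O(1)}$ time. Finally, bucket the queries by answer word and compute the resulting state once per nonempty bucket. ∎

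## 5. Proof of Theorem 2

Put $\delta=\varepsilon/5$. Start all queries in the state $(\text{root},2^{-W}I)$, and proceed in rounds.

In each round, group the queries that have not reached a leaf by their state. For a group in state $(v,F)$, let $L$ be the largest power of two not exceeding
$$\max\{1,\ \min\{\delta h(v),\,D/\lambda\}\},$$
and apply Proposition 6. Frames and validity do not depend on $\rho$, so $\rho$ may change between rounds. By Lemma 4(a), a query that reaches a leaf reaches the correct one.

**There are $O(\lambda)$ rounds.** Fix a query, and consider a round in which it does not reach a leaf. One of two cases occurs.

- *At least $L/2$ moves are zooms.* By Lemma 4(b), $\log|\det F|$ increases by at least $\rho L/2=W/(2\lambda)$. This quantity never decreases. By Lemma 3 it stays between $-dW$ and $dW+\log d!$. So there are $O(\lambda)$ such rounds.
- *At least $L/2$ moves are descents.* Then $h(v)$ decreases by at least $\frac14\min\{\delta h(v),D/\lambda\}$. A decrease of $D/(4\lambda)$ occurs at most $4\lambda$ times. A decrease by a fraction $\delta/4$ occurs $O(\log D)$ times.

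**Cost of a round.** To group the queries, keep at each node a balanced search tree of the frames in use. By Lemma 3, this costs $O(\lambda)$ per query.

There are $O(D^{2d})$ groups at node $v$, and each satisfies $20^L\le20\cdot2^{\varepsilon h(v)}$. A round therefore costs
$$O(n\lambda)+D^{O(1)}\sum_v2^{\varepsilon h(v)}.$$
Multiplying by $O(\lambda)$ proves Theorem 2. ∎

**Avoiding division.** The algorithm divides by numbers other than powers of two only when rounding $\gamma$ and $M$ in Lemma 5. Write either one as $Q/\Delta$, with $Q$ integral and $\Delta$ a positive integer. Find the leading bit of $\Delta$ in constant time [9]. Then $O(\log\lambda)$ steps of long division give a dyadic number $\theta$ with
$$1-\frac1{8\lambda}\le\theta\Delta\le1.$$
Use $\theta Q$ in place of $Q/\Delta$.

This scales the approximated quantities by a product $\alpha$ of at most $\log L+1\le\lambda$ factors of the form $\theta\Delta$. Hence $7/8\le\alpha\le1$. The error estimates in Lemma 5 still hold for the scaled quantities, and signs are unchanged. A zoom is chosen only when $|\alpha y|<13/16$, which implies $|y|<1$. All moves remain legal.

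## 6. Proof of Theorem 1

In homogeneous integer coordinates, comparing a point with a line or hyperplane is a linear test.

### 6.1 The slab problem

Let $r=\lceil\log^\kappa m\rceil$. Build a perfectly balanced search tree on every $r$-th segment or hyperplane. Its height is $O(\log m)$, and $\sum_v2^{h(v)/2}=O(1+m/r)$. Theorem 2 routes all queries through it in $O(n(\log\log m)^2+m)$ time. Finish each query by binary search among at most $r$ objects, in $O(\log\log m)$ time.

### 6.2 A decision tree for planar point location

We use a variant of Preparata's trapezoid method [10] in which every subtree is balanced.

**Lemma 7.** Given $k\ge2$ nonvertical segments that meet only at common endpoints, we can build in $O(k\log^3k)$ time a linear decision tree of height $O(\log k)$ with
$$\sum_v2^{h(v)/6}=O(k\log^2k).$$
The tree finds the segment immediately below any query that lies on no segment and on no vertical line through an endpoint.

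*Proof.* Each node $v$ has an open, possibly unbounded trapezoid $\tau_v$. Its sides are vertical, and its top and bottom lie on input segments. The root's trapezoid is the whole plane.

Let $k_v$ count the segments meeting $\tau_v$. Let $p_v\le2k_v$ count the endpoints in $\tau_v$, with multiplicity. A segment meeting $\tau_v$ is *short* if it has an endpoint there. Otherwise it is *long*, and crosses from side to side.

If $k_v=0$, then $v$ is a leaf, and its answer is the bottom segment of $\tau_v$, if there is one. Otherwise we perform a *phase* of at most three cuts.

List the long segments and the gaps into which they divide $\tau_v$, from bottom to top. Give each long segment weight 1, and give each gap the number of short segments in it. Take the first item at which the cumulative weight exceeds $k_v/2$.

- If it is a segment, cut along it.
- If it is a gap, isolate it by cutting along its at most two bounding long segments. Then cut the gap vertically through its median endpoint.

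Start a new phase in each resulting trapezoid.

Each resulting trapezoid has at most half the segments, or at most half of a previously positive number of endpoints. Neither count ever increases. Along a downward path from an internal node $v$, at most $2\log k_v+3$ phases therefore begin. Hence $h(v)\le6\log k_v+11$, and $2^{h(v)/6}=O(k_v+1)$ for every node.

A segment passes to both children only at a vertical cut, and only when the trapezoid being cut contains one of its endpoints. This happens at most twice per depth. So a segment meets at most $1+2j$ trapezoids at depth $j$, which gives $\sum_vk_v=O(k\log^2k)$.

Internal nodes have $k_v\ge1$, so this also bounds the number of nodes. Sorting costs $O(k_v\log k)$ at each node, which gives the construction time. ∎

### 6.3 General subdivisions

We use the separator reduction of [1], with three published deterministic results:

- Polygons can be triangulated in linear time [11].
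- A planar triangulation can be preprocessed in linear time for logarithmic-time point location [12].
- Given an $N$-vertex planar graph and a parameter $r$, one can find in $O(N)$ time a set of $O(N/\sqrt r)$ vertices whose deletion leaves components with at most $r$ vertices [13, 14].

Enclose the subdivision and the queries in a large triangle, connect it to the subdivision, and triangulate all faces. It suffices to find a closed triangle containing each query. A constant number of further tests then detects whether the query lies on an edge or vertex.

We first remove degeneracies. Every nonzero coordinate difference or orientation determinant has absolute value between $2^{-O(w)}$ and $2^{O(w)}$. A shear with coefficient $2^{-\Theta(w)}$ therefore eliminates vertical edges. Next translate each query by $(\eta,\eta^2)$, for a sufficiently small $\eta=2^{-\Theta(w)}$. This moves it off all edges and all vertical lines through vertices, without changing any nonzero sign. Coordinates still have $O(w)$ bits.

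Apply the separator result to the dual graph of the triangulation, with $r=\lceil\log^{2\kappa+6}m\rceil$. Make each component a *piece*, and make each deleted triangle a piece by itself. Call an edge a *boundary edge* if it separates two pieces or lies on the outer triangle. There are
$$k=O(1+m/\log^{\kappa+3}m)$$
boundary edges.

Apply Lemma 7 to these edges, and then apply Theorem 2 with $\varepsilon=1/6$. This finds the boundary edge immediately below every query in $O(n(\log\log m)^2+m)$ time. The query belongs to the piece on the upper side of that edge.

Each piece is a connected plane graph with $O(r)$ edges. Complete each piece to a triangulation and preprocess it for point location, in $O(m)$ total time. Finish each query in $O(\log r)=O(\log\log m)$ time. This proves Theorem 1. ∎

## 7. Applications

The following reductions are known [1, 15]. We recall them to verify that their overhead fits within the new bound. In this section only, we make the customary general-position assumptions.

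**Corollary 8.** There are Las Vegas algorithms for the following problems.

(a) The convex hull of $n$ points in three dimensions, in expected time $O(n(\log\log H)^2)$, where $H\le n$ is the number of hull vertices.

(b) The $K$ intersections and the trapezoidal decomposition of $n$ segments, in expected time $O(n(\log\log n)^2+K)$.

(c) A triangulation of an $n$-vertex polygon with holes, in expected time $O(n(\log\log n)^2)$.

*Proof.* Both (a) and (b) use a random sample $R$ of size $r=\lceil n/\log n\rceil$ and a decomposition into cells $\tau$ defined by $R$. Let $n_\tau$ be the number of input planes or segments crossing $\tau$. For the decompositions below, the Clarkson–Shor moment bound [15] states that
$$\mathbb E\sum_\tau(1+n_\tau r/n)^2=O(r+Kr^2/n^2),$$
with $K=0$ in (a). Consequently,
$$\mathbb E\sum_\tau(1+n_\tau)\log(2+n_\tau)=O(n\log\log n+K).\tag{6}$$

(a) Put the origin at the centroid of four input points, and add those points to $R$. By polarity, we must intersect the halfspaces $p\cdot x\le1$, one for each input point $p$.

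Compute the sample's intersection $P_R$ in $O(r\log r)=O(n)$ time. Triangulate each facet from its lexicographically first vertex. The cells are the tetrahedra joining these triangles to the origin.

For every input point $p\ne0$, find a vertex of $P_R$ maximizing $p\cdot x$. This is point location in the normal fan of $P_R$. Intersecting the fan with the faces of a cube gives six planar subdivisions of size $O(r)$, so Theorem 1 applies.

The vertices with $p\cdot x>1$ form a connected subgraph of the degree-three graph of $P_R$. A graph search thus lists all cells crossed by the plane $p\cdot x=1$, in time proportional to their number plus one. Solve each cell with an $O(n_\tau\log n_\tau)$ algorithm and glue the results. By (6), the total expected time is $O(n(\log\log n)^2)$.

For output sensitivity, use Chan's grouping method [16]. Once the hulls of groups of size $k$ are known, linear preprocessing allows each gift-wrapping step to run in $O((n/k)\log k)$ time. The full hull needs $O(H)$ steps.

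Try $k=\min\{n,2^{2^{2^j}}\}$ for $j=1,2,\dots$, abandoning a trial after $\sqrt k$ steps unless $k=n$. Trial $j$ costs $O(4^jn)$ expected time. It succeeds once $2^j\ge\log\log H+O(1)$. Summing over the trials gives (a).

(b) Compute the trapezoidal decomposition of $R$ in $O(n+K)$ expected time [15]. Its trapezoids are the cells. Locate one endpoint of every segment using Theorem 1, and trace the segment through the cells.

If $\tau$ has $\ell_\tau$ neighbors, binary search finds the next cell in $O(1+\log\ell_\tau)$ time. By planarity, $\sum_\tau\ell_\tau$ is linear in the number of cells. Since $x\log y\le x\log x+y$ for positive $x$ and $y$, the tracing cost is bounded by (6).

Solve each cell in $O(n_\tau\log n_\tau+K_\tau)$ expected time, where $K_\tau$ counts its intersections. Merge the results along cell boundaries in linear time. Equation (6) gives the claimed bound.

(c) Compute the trapezoidal decomposition of the polygon's edges by (b). A triangulation can be obtained from it in linear time [17]. ∎

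## 8. What remains open

The best known bound for integer sorting at all word sizes is $O(n\sqrt{\log\log n})$ expected time [8]. Our bounds are within a factor $(\log\log n)^{3/2}$ of this, but do not match it. The applications in Corollary 8 are randomized. This includes (c), for which [2] states its slower bound deterministically.
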